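\documentclass{amsart}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\def\C{\mathbb{C}}
\def\OO{\mathscr{O}}
\def\LL{\mathscr{L}}
\def\cA{\mathscr{A}}
\def\HH{\mathscr{H}}
\def\mm{\mathfrak{m}}
\def\fg{\mathfrak{g}}
\def\bP{\mathbf{P}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\rM}{M}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
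\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{secnumber}[theorem]{}
\numberwithin{equation}{theorem}

\title{The theta map is never an embedding in rank at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complex curve of genus $g\ge 2$ and $\LL$ the determinant line bundle on the moduli space $\SU_X(r)$ of semi-stable bundles of rank $r$ with trivial determinant. For $r=2$ and $X$ non-hyperelliptic, $\LL$ is known to be very ample. We prove that for $r\ge 3$ it is very ample on no curve. We also show that $\LL^k$ is not very ample if $r\ge 6k$, or if $r\ge 2k+2$ and $g\ge 2k+1$, and that it has base points if $r\ge 4k(k+1)$. These bounds come from a surjection of the algebra of generalized theta functions onto an algebra of matrix semi-invariants.
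\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\setcounter{subsection}{1}

\begin{secnumber}\label{sss:history}
A theorem of Lefschetz says that the theta functions of order three embed a Jacobian in a projective space, whatever its dimension. The non-abelian counterpart of the Jacobian of a smooth projective complex curve $X$ of genus $g\ge2$ is the moduli space $\SU_X(r)$ of semi-stable vector bundles of rank $r\ge 2$ with trivial determinant. Dr\'ezet and Narasimhan \cite{DN89} proved that its Picard group is generated by an ample line bundle $\LL$. Beauville, Narasimhan and Ramanan \cite{BNR89} identified the rational map defined by $\LL$ with the \textit{theta map}
\[
\theta:\SU_X(r)\dashrightarrow |r\Theta|\simeq\mathbb{P}^{r^g-1},\qquad E\mapsto\{L\in\mathrm{Pic}^{g-1}(X)\mid \rH^0(X,E\otimes L)\neq0\}.
\]

In rank two, this map is completely understood. It is an isomorphism for $g=2$ by Narasimhan--Ramanan \cite{NR69}, and it has degree two for a hyperelliptic curve of genus $\ge3$ by Beauville \cite{Bea88}. For every other curve it is a closed immersion, by the works of Narasimhan--Ramanan \cite{NR87}, Brivio--Verra \cite{BV96} and van Geemen--Izadi \cite{vGI01}.

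Much less is known in higher rank; we refer to the surveys \cite{Bea06,Pop13}. Raynaud \cite{Ray82} discovered base points of $\LL$, and Hein \cite{Hei07} constructed base points of its powers. The ranks of their bundles grow with the genus. For a fixed rank and a general curve of large genus, Brivio and Verra \cite{BV12} proved that $\theta$ is generically injective. Building on a theorem of Faltings \cite{Fal93}, Popa--Roth \cite{PR03} and Esteves--Popa \cite{EP04} showed that $\LL^k$ is base point free, separates points and embeds the stable locus as soon as $k$ exceeds a quadratic function of $r$.
\end{secnumber}

These works leave open the following question.

\begin{question}\label{q:main}
For which $r$ and $X$ is the theta map an embedding? Given $r$, is $\LL$, or a power of $\LL$ independent of $r$, very ample on $\SU_X(r)$ when $X$ is general of large genus?
\end{question}

This article answers question \ref{q:main}. Our first result concerns the theta map itself.

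\begin{theorem}[\S~\ref{ss:proofA}]\label{t:A}
For every curve $X$ of genus $\ge2$ and every $r\ge3$, the differential of $\theta$ at the trivial bundle is not injective.
\end{theorem}

Together with the rank two results of \ref{sss:history}, this gives the full classification.

\begin{coro}\label{c:class}
The line bundle $\LL$ is very ample on $\SU_X(r)$ if and only if $r=2$ and $X$ is either non-hyperelliptic or of genus two.
\end{coro}

Our second result shows that the exponent in a non-abelian Lefschetz theorem has to grow at least linearly with the rank, on every curve.

\begin{theorem}[\ref{t:general}]\label{t:B}
Let $k\ge1$ be an integer.

\textnormal{(i)} If $r\ge\max\{2k+2,\ 6k+4-2g\}$, then $\LL^k$ is not very ample on $\SU_X(r)$, and the algebra $\bigoplus_{j\ge0}\rH^0(\SU_X(r),\LL^j)$ is not generated in degrees $\le k$.

\textnormal{(ii)} If $r\ge4k(k+1)$, then $\LL,\LL^2,\dots,\LL^k$ have a common base point on $\SU_X(r)$.
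\end{theorem}

In particular, if $\LL^k$ is very ample, then $k>r/6$, and $k\ge\lfloor r/2\rfloor$ when $g\ge r-1$. We deduce theorem \ref{t:B} from the following statement, which lets us transport polynomial identities of matrices to the moduli space.

\begin{theorem}[\ref{t:surj}]\label{t:C}
For $1\le N\le r/2$, there exists a surjective homomorphism of algebras
\[
\bigoplus_{k\ge0}\rH^0(\SU_X(r),\LL^k)\twoheadrightarrow \C[\rM_N^{g+1}]^{\SL_N\times\SL_N},
\]
which sends sections of $\LL^k$ to homogeneous polynomials of degree $kN$.
\end{theorem}

\begin{rem}
(i) We prove theorems \ref{t:B} and \ref{t:C} for a determinant of any degree $d$, with $\gcd(r,d)$ in the role of $r$ and with other constants. They give no lower bound when $r$ and $d$ are coprime.

(ii) The tangent vectors found in theorems \ref{t:A} and \ref{t:B}(i) lie at strictly semi-stable points. We make no claim about the differential of $\theta$ on the stable locus, and we do not determine the exact smallest very ample power of $\LL$.

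(iii) Relations between bundles on curves and tuples of matrices go back at least to King--Schofield \cite{KS99}. \'Alvarez-C\'onsul and King \cite{ACK07} embedded moduli of sheaves into moduli of Kronecker modules by means of theta functions. Theorem \ref{t:C} gives an embedding in the opposite direction. For $N=1$ and $r=2$, it is the classical linear space $\mathbb{P}^g\subset\SU_X(2)$ of extensions of line bundles (cf.\ \cite{Ber92}).

(iv) The pencil behind theorem \ref{t:B}(ii) is a three-variable variant of an example of Derksen and Makam \cite{DM17}. The idea of using the Cayley--Hamilton theorem there is theirs.
\end{rem}

\begin{secnumber}
Let us indicate how the proofs go.

The tangent space of $\SU_X(3)$ at the trivial bundle has dimension of order $g^6$, whereas $\LL$ has $3^g$ independent sections. So a global count proves theorem \ref{t:A} only in small genus. For larger $g$, we uniformize the moduli space at a point of $X$. This gives a grading on the cotangent space, and the component of weight $w$ of a section of $\LL$ is controlled by the invariant vectors of energy $w$ in the basic representation of $\widehat{\mathfrak{sl}}_3$. In weight nine, the cotangent space has dimension at least $25$, while the invariant vectors form a space of dimension $24$.

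For theorem \ref{t:C}, we fix line bundles $E_\pm$ of degrees $\pm1$. A point $(P_0,\dots,P_g)$ of $\rM_N^{g+1}$ defines an extension of $E_+^{\oplus N}$ by $E_-^{\oplus N}$. On these extensions, the theta function of a general bundle of rank $k$ equals $\det(\sum P_a\otimes A_a)$ for a general tuple $(A_a)$ of $k\times k$ matrices. Such determinants span the semi-invariants.

For theorem \ref{t:B}(i), we construct a tangent vector along which the derivative of this determinant is a multiple of the trace of the standard polynomial of degree $2k+1$, evaluated on certain $k\times k$ matrices. It vanishes by the Amitsur--Levitzki theorem. When $g<2k+1$, we supply the missing variables by resolvents, each of which costs only one row and one column. This keeps the bound linear in every genus.
\end{secnumber}

\begin{secnumber}
The article is organized as follows. Section \ref{s:review} collects the results on theta functions and on invariants of matrices that we use. In section \ref{s:trivial}, we study the theta map at the trivial bundle and prove theorem \ref{t:A}. Section \ref{s:pencils} contains the proof of theorem \ref{t:C}, and section \ref{s:identities} that of theorem \ref{t:B}.
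\end{secnumber}

\subsection{Notations and conventions}

\begin{secnumber}\label{sss:notation}
We work over $\C$. We fix a smooth connected projective curve $X$ of genus $g\ge2$, with canonical bundle $\omega$, and we write $\rH^i(F)$ for $\rH^i(X,F)$. We denote by $\rM_n$ the space of $n\times n$ matrices, by $\mathfrak{S}_m$ the symmetric group, and by $\C[\varepsilon]$ the ring of dual numbers.

Let $L$ be a line bundle on a projective variety $Y$ and $y\in Y$ a point which is not a base point of $L$. The map defined by $L$ has injective differential at $y$ if and only if $\rH^0(Y,L)\to L\otimes\OO_{Y,y}/\mm_y^2$ is surjective.
\end{secnumber}

\section{Review of theta functions and of matrix invariants}\label{s:review}

\subsection{Generalized theta functions}

\begin{secnumber}\label{sss:theta}
Let $\Lambda$ be a line bundle of degree $d$ on $X$ and $\SU_X(r,\Lambda)$ the moduli space of semi-stable bundles of rank $r$ and determinant $\Lambda$. We set
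\[
h=\gcd(r,d),\qquad r=hr_0,\qquad d=hd_0.
\]
Let $\LL$ be the ample generator of the Picard group of $\SU_X(r,\Lambda)$. We put $\cA_k=\rH^0(\SU_X(r,\Lambda),\LL^k)$ and $\cA=\bigoplus_{k\ge0}\cA_k$.

A \textit{test bundle of level $k$} is a vector bundle $V$ on $X$ of rank $kr_0$ and slope $g-1-d/r$. For any vector bundle $F$, we have
\[
\chi(V\otimes F)=k\,\nu(F),\qquad\textnormal{where }\nu(F)=r_0\deg F-d_0\rk F.
\]
If $\nu(F)=0$ and $\rH^0(V\otimes F)=0$, then $F$ is semi-stable. Indeed, a destabilizing subbundle $F'$ would satisfy $\chi(V\otimes F')>0$.

A test bundle $V$ of level $k$ defines a section $\theta_V\in\cA_k$, up to a non-zero scalar, with the following property \cite{DN89}. Let $\mathscr{E}$ be a family of semi-stable bundles of rank $r$ and determinant $\Lambda$ over a variety $S$, with classifying map $\varphi$. Let $u:K^0\to K^1$ be a complex of vector bundles on $S$ computing the relative cohomology of $V\otimes\mathscr{E}$. Then there is an isomorphism $\varphi^*\LL^k\simeq\det K^1\otimes(\det K^0)^{-1}$ taking $\varphi^*\theta_V$ to $\det u$.
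\end{secnumber}

We need the next result only when $r_0>1$.

\begin{theorem}[Hirschowitz; \cite{RT99}, \cite{KS99} \S~2]\label{t:Hirsch}
Let $F,F'$ be general vector bundles of given ranks and degrees with $\chi(F^\vee\otimes F')\ge0$. Then $\Ext^1(F,F')=0$. If $\chi(F^\vee\otimes F')>0$, a general morphism $F\to F'$ is injective when $\rk F<\rk F'$, and surjective when $\rk F>\rk F'$.
\end{theorem}

\subsection{Invariants of matrices}

\begin{secnumber}\label{sss:traces}
The polynomial functions on $\rM_n^m$ which are invariant under simultaneous conjugation are generated by the traces of words \cite{Pro76}. The same holds for $\mathfrak{sl}_n^m$. For $n=3$, the minimal generators are known. We denote by $\mathbb{S}_\lambda$ the Schur functor of a partition $\lambda$.
\end{secnumber}

\begin{theorem}[Abeasis--Pittaluga \cite{AP89}; see also \cite{BD08}]\label{t:AP}
Let $\mm$ be the augmentation ideal of $\C[\mathfrak{sl}_3^{\,g}]^{\SL_3}$. As a representation of $\GL_g$, the space $\mm/\mm^2$ is the direct sum of the $\mathbb{S}_\lambda(\C^g)$, where $\lambda$ runs through
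\[
(2),\ (3),\ (1^3),\ (2^2),\ (2,1^2),\ (3,1^2),\ (2^2,1),\ (1^5),\ (3^2),\ (3,1^3).
\]
\end{theorem}

The references treat $\rM_3^g$, where the traces of the $g$ matrices add a summand $\lambda=(1)$.

\begin{secnumber}\label{sss:AL}
The \textit{standard polynomial} of degree $m$ is
\[
\St_m(x_1,\dots,x_m)=\sum_{\pi\in\mathfrak{S}_m}\sgn(\pi)\,x_{\pi(1)}\cdots x_{\pi(m)}.
\]
We use two classical facts, whose relationship was brought to light by Kostant.
\begin{itemize}
\item[(a)] (Amitsur--Levitzki \cite{AL50}) $\St_m$ vanishes identically on $\rM_j$ if $m\ge2j$.
\item[(b)] (\cite{Kos58}, \cite{Pro15}) The algebra $(\bigwedge\rM_n^\vee)^{\GL_n}$ of invariant alternating multilinear forms is the exterior algebra on the forms $\tr\St_1,\tr\St_3,\dots,\tr\St_{2n-1}$.
\end{itemize}
\end{secnumber}

\begin{secnumber}\label{sss:semi}
Let $N\ge1$ and $\gamma\ge2$. We call $\bP=\rM_N^{\gamma+1}$ the space of \textit{pencils}, and we also write a pencil $P=(P_0,\dots,P_\gamma)$ as a matrix of linear forms $\sum_a z_aP_a$. The group $\GL_N\times\GL_N$ acts by left and right multiplication. We have
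\[
R(N,\gamma):=\C[\bP]^{\SL_N\times\SL_N}=\bigoplus_{k\ge0}R_k,
\]
where $R_k$ consists of the invariants which are homogeneous of degree $kN$. For $A=(A_0,\dots,A_\gamma)\in\rM_k^{\gamma+1}$, we set
\[
D_A(P)=\det\Bigl(\sum_{a=0}^\gamma P_a\otimes A_a\Bigr).
\]
\end{secnumber}

\begin{theorem}[\cite{DW00}, \cite{DZ01}, \cite{SV01}]\label{t:FFT}
The space $R_k$ is spanned by the functions $D_A$, for $A\in\rM_k^{\gamma+1}$.
\end{theorem}

Since $A\mapsto D_A$ is a polynomial map, it is enough to let $A$ run through a Zariski dense subset. Multiplying all the $A_a$ on the left by the same invertible matrix only rescales $D_A$. So it is also enough to take $A_0=1$ and $(A_1,\dots,A_\gamma)$ in a dense subset of $\rM_k^\gamma$.

\section{The theta map at the trivial bundle}\label{s:trivial}

Throughout this section, the determinant is trivial. We set $G=\SL_r$ and $\fg=\mathfrak{sl}_r$, and we denote by $o\in\SU_X(r)$ the class of the trivial bundle. It is not a base point of $\LL$, since a general line bundle of degree $g-1$ has no sections.

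\subsection{A grading on the local ring}

\begin{secnumber}\label{sss:family}
We fix a point $x\in X$ which is not a Weierstrass point, and a local coordinate $t$ at $x$. The polar parts $t^{-1},\dots,t^{-g}$ give a basis of $\rH^1(\OO_X)$.

Let $Z=(Z_1,\dots,Z_g)$ be the universal point of the formal completion of $\fg^g$ at the origin. Over each infinitesimal neighborhood of the origin,
\[
\exp(Z_1t^{-1}+\dots+Z_gt^{-g})
\]
is a Laurent polynomial with values in $G$. Gluing the trivial bundles on $X\setminus\{x\}$ and on the formal disc at $x$ with this matrix \cite{BL94}, we get a formal deformation of $\OO_X^{\oplus r}$ with trivial determinant. Its Kodaira--Spencer map is a $G$-equivariant isomorphism $\fg^g\simeq\rH^1(\OO_X)\otimes\fg$.

Conjugating $Z$ by an element of $G$ does not change the isomorphism class of the family. Hence the classifying map gives a homomorphism
\begin{equation}\label{eq:local}
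\widehat{\OO}_{\SU_X(r),o}\to B_r:=\C[[\fg^g]]^G.
\end{equation}
\end{secnumber}

\begin{lemma}\label{l:local}
The homomorphism \eqref{eq:local} is an isomorphism.
\end{lemma}

\begin{proof}
By Luna's slice theorem (see \cite{Las96}), there is a miniversal deformation of $\OO_X^{\oplus r}$ with trivial determinant over the formal completion of $\rH^1(\OO_X)\otimes\fg\simeq\fg^g$, whose Kodaira--Spencer map is the identity, and whose classifying map identifies $\widehat{\OO}_{\SU_X(r),o}$ with $B_r$. The family of \ref{sss:family} is induced from this one by an endomorphism of $\C[[\fg^g]]$ which is the identity on the tangent space. So \eqref{eq:local} becomes an endomorphism of $B_r$ which preserves the filtration by order of vanishing and induces the identity on the associated graded ring. This filtration is complete, and the lemma follows.
\end{proof}

\begin{secnumber}\label{sss:weight}
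We give the entries of $Z_i$ the \textit{weight} $i$. Every $f\in B_r$ is a formal sum $\sum_{w\ge0}f_w$ of invariant polynomials of weight $w$. If $\mm$ is the maximal ideal of $B_r$, the finite dimensional algebra $B_r/\mm^2$ is graded by the weight.
\end{secnumber}

\subsection{Expansion of the sections of $\LL$}

\begin{secnumber}\label{sss:BL}
Let $\HH=\bigoplus_{w\ge0}\HH_w$ be the basic representation of the affine Lie algebra $\widehat{\fg}$, graded by the energy, and $v_0\in\HH_0$ a highest weight vector. Each $\HH_w$ is a finite dimensional representation of $G$, and $\fg\,t^{-i}$ sends $\HH_w$ to $\HH_{w+i}$.

The orbit map of the line $\C v_0$ embeds the affine Grassmannian $G(\C(\!(t)\!))/G(\C[[t]])$ in the space of lines of $\HH$. By \cite{BL94}, the restriction of $\OO(1)$ is the pullback of the determinant line bundle, and $\cA_1$ is identified in this way with the space of linear forms on $\HH$ which are invariant under $\fg\otimes\OO(X\setminus\{x\})$. In particular, these forms are $G$-invariant.

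On the family of \ref{sss:family}, the vector $\exp(\sum Z_it^{-i})v_0$ trivializes $\OO(-1)$. In the dual trivialization, the section given by a linear form $\ell$ is the series
\[
\tau_\ell(Z)=\ell\bigl(\exp(Z_1t^{-1}+\dots+Z_gt^{-g})\,v_0\bigr)\in B_r.
\]
Choose a section $\ell_0$ which does not vanish at $o$. Then $\tau_{\ell_0}$ is a unit of $B_r$, and \eqref{eq:local} sends $\ell/\ell_0$ to $\tau_\ell/\tau_{\ell_0}$. By lemma \ref{l:local}, the differential of $\theta$ at $o$ is injective if and only if
\begin{equation}\label{eq:jet}
\cA_1\to B_r/\mm^2,\qquad\ell\mapsto\tau_\ell
\end{equation}
is surjective.
\end{secnumber}

\begin{lemma}\label{l:24}
Assume $r=3$. The components of weight $9$ of the series $\tau_\ell$, $\ell\in\cA_1$, span a vector space of dimension at most $24$.
\end{lemma}

\begin{proof}
The component of weight $w$ of $\exp(\sum Z_it^{-i})v_0$ takes its values in $\HH_w$. So $(\tau_\ell)_w$ depends only on the restriction of $\ell$ to $\HH_w$, which is $G$-invariant. It remains to show that $\dim\HH_9^G=24$.

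By Frenkel--Kac \cite{FK80}, for each element $\alpha$ of the root lattice, the $\alpha$-eigenspace of the maximal torus in $\HH$ has graded dimension $q^{(\alpha,\alpha)/2}\prod_{n\ge1}(1-q^n)^{-2}$. Let $\rho$ be the half sum of the positive roots. The Weyl character formula gives
\[
\sum_{w\ge0}\dim(\HH_w^G)\,q^w=\frac{\sum_{\sigma\in\mathfrak{S}_3}\sgn(\sigma)\,q^{(\rho-\sigma\rho,\rho-\sigma\rho)/2}}{\prod_{n\ge1}(1-q^n)^2}=\frac{1-2q+2q^3-q^4}{\prod_{n\ge1}(1-q^n)^2}.
\]
The coefficients of $q^0,\dots,q^9$ in $\prod_{n\ge1}(1-q^n)^{-2}$ are
\[
1,\ 2,\ 5,\ 10,\ 20,\ 36,\ 65,\ 110,\ 185,\ 300.
\]
Hence $\dim\HH_9^G=300-2\cdot185+2\cdot65-36=24$.
\end{proof}

\begin{lemma}\label{l:25}
Assume $r=3$.

\textnormal{(i)} If $g\ge7$, the component of weight $9$ of $B_3/\mm^2$ has dimension at least $25$.

\textnormal{(ii)} If $2\le g\le6$, then $\dim B_3/\mm^2>3^g$.
\end{lemma}

\begin{proof}
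(i) By theorem \ref{t:AP}, this dimension is the number of semi-standard tableaux of one of the ten listed shapes, with entries in $\{1,\dots,g\}$ adding up to $9$. The entries of a tableau of shape $(1^5)$ or $(3,1^3)$ add up to at least $12$. For the other shapes, the tableaux with positive entries of sum $9$ are the following, with rows separated by slashes.
\[
\begin{array}{c|l|c}
\lambda&\textnormal{tableaux}&\textnormal{number}\\ \hline
(2)&18,\ 27,\ 36,\ 45&4\\
(3)&117,\ 126,\ 135,\ 144,\ 225,\ 234,\ 333&7\\
(1^3)&1/2/6,\ 1/3/5,\ 2/3/4&3\\
(2^2)&11/25,\ 11/34,\ 12/24,\ 12/33&4\\
(2,1^2)&11/2/5,\ 11/3/4,\ 12/2/4,\ 13/2/3&4\\
(3,1^2)&111/2/4,\ 112/2/3&2\\
(2^2,1)&11/22/3&1\\
(3^2)&111/222&1
\end{array}
\]
There are $26$ of them, and only the first one has an entry larger than $7$.

(ii) By theorem \ref{t:AP} and the hook content formula, $\dim\mm/\mm^2$ equals
\[
9,\quad45,\quad185,\quad602,\quad1629
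\]
for $g=2,3,4,5,6$ respectively. The corresponding values of $3^g-1$ are $8$, $26$, $80$, $242$ and $728$.
\end{proof}

\subsection{Proof of theorem \ref{t:A}}\label{ss:proofA}

\begin{secnumber}
Assume first that $r=3$. We show that \eqref{eq:jet} is not surjective. For $g\le6$, this follows from lemma \ref{l:25}(ii), as $\dim\cA_1=3^g$ by \cite{BNR89}. For $g\ge7$, lemmas \ref{l:24} and \ref{l:25}(i) show that the composition of \eqref{eq:jet} with the projection to weight $9$ is not surjective.

Assume now that $r>3$. The morphism
\[
j:\SU_X(3)\to\SU_X(r),\qquad E\mapsto E\oplus\OO_X^{\oplus(r-3)}
\]
satisfies $j^*\LL\simeq\LL$. It is compatible with the families of \ref{sss:family} through the inclusion $\mathfrak{sl}_3\subset\mathfrak{sl}_r$. By lemma \ref{l:local}, the map induced by $j$ on the complete local rings at the trivial bundles is the restriction $B_r\to B_3$. This map is surjective, because $B_3$ is topologically generated by traces of words (\ref{sss:traces}). So the surjectivity of \eqref{eq:jet} in rank $r$ would imply its surjectivity in rank three. \hfill\qed
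\end{secnumber}

\section{From matrix pencils to vector bundles}\label{s:pencils}

We return to an arbitrary determinant $\Lambda$, with the notation of \ref{sss:theta}. In this section and in the next one, we set
\[
\gamma=r_0^2(g-1)+1,\qquad c=\begin{cases}2&\textnormal{if }r_0=1,\\3&\textnormal{if }r_0>1.\end{cases}
\]
The rank and the degree of a test bundle of level one are coprime. So the stable ones form a smooth connected fine moduli space $\mathscr{U}$, of dimension $\gamma\ge2$. For the trivial determinant, we have $h=r$, $\gamma=g$ and $c=2$.

\subsection{Matrices associated to a test bundle}

\begin{secnumber}\label{sss:good}
Let $E_+,E_-,E_0$ be vector bundles with
\begin{equation}\label{eq:types}
\nu(E_\pm)=\pm1,\qquad\nu(E_0)=0,\qquad\rk E_++\rk E_-=cr_0,\qquad\rk E_0=r_0.
\end{equation}
We say that a test bundle $V$ of level $k$ is \textit{good} if
\[
\rH^1(V\otimes E_+)=\rH^0(V\otimes E_-)=\rH^0(V\otimes E_0)=0.
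\]
This is an open condition. If it holds, each $\xi\in\Ext^1(E_+,E_-)$ defines by cup product a linear map between vector spaces of dimension $k$:
\[
\xi(V):\rH^0(V\otimes E_+)\to\rH^1(V\otimes E_-).
\]
When $k=1$ and $\xi'(V)\neq0$, the ratio $\xi(V)/\xi'(V)$ is a well-defined number.
\end{secnumber}

\begin{lemma}\label{l:level1}
There exist bundles $E_+,E_-,E_0$ as in \eqref{eq:types}, classes $\xi_0,\dots,\xi_\gamma\in\Ext^1(E_+,E_-)$ and a good bundle $V_0\in\mathscr{U}$ with $\xi_0(V_0)\neq0$, such that the rational map
\[
\beta:\mathscr{U}\dashrightarrow\C^\gamma,\qquad V\mapsto\bigl(\xi_a(V)/\xi_0(V)\bigr)_{1\le a\le\gamma}
\]
is \'etale at $V_0$.
\end{lemma}

\begin{proof}
For a good $V\in\mathscr{U}$, choose generators
\[
s_V:V^\vee\to E_+,\qquad\sigma_V:E_-\otimes\omega^{-1}\to V^\vee
\]
of the lines $\rH^0(V\otimes E_+)$ and $\rH^1(V\otimes E_-)^\vee$. Under Serre duality, the linear form $\xi\mapsto\xi(V)$ corresponds, up to a non-zero scalar, to
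\[
s_V\circ\sigma_V\in\Hom(E_-\otimes\omega^{-1},E_+)=\Ext^1(E_+,E_-)^\vee.
\]
We claim that for suitable $E_\pm,E_0$, there is a dense open subset of $\mathscr{U}$ consisting of good bundles, on which $s_V\circ\sigma_V\neq0$ and the morphism $V\mapsto[s_V\circ\sigma_V]$ has finite fibers.

If $r_0=1$, take any line bundles $E_\pm$ and $E_0$ of degrees $d_0\pm1$ and $d_0$. A general $V$ is good. The product $s_V\sigma_V$ is non-zero, and its divisor contains that of $s_V$. The latter divisor determines $V$, whence the claim.

If $r_0>1$, choose integers $r_+,d_+$ with $r_0d_+-d_0r_+=1$ and $r_0<r_+<2r_0$. Take general bundles $E_+$, $E_-$ and $E_0$ whose ranks and degrees are $(r_+,d_+)$, $(3r_0-r_+,3d_0-d_+)$ and $(r_0,d_0)$. Both $E_+$ and $E_-$ have rank $>r_0$. By theorem \ref{t:Hirsch}, a general $V$ is good, with $s_V$ injective and $\sigma_V$ surjective. Then $V^\vee$ is isomorphic to the image of $s_V\circ\sigma_V$, whence the claim.

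Choose $\xi_0$ such that $\xi_0(V)\neq0$ for a general $V$. By the claim, the functions $\xi(V)/\xi_0(V)$ generate a field of transcendence degree $\gamma$. We choose $\xi_1,\dots,\xi_\gamma$ giving a transcendence basis. Then $\beta$ is dominant, and therefore \'etale at a general point.
\end{proof}

We fix such data from now on. For a good test bundle $V$ of level $k$, a choice of bases of $\rH^0(V\otimes E_+)$ and $\rH^1(V\otimes E_-)$ turns $(\xi_0(V),\dots,\xi_\gamma(V))$ into an element of $\rM_k^{\gamma+1}$. Let $\Sigma_k\subset\rM_k^{\gamma+1}$ be the set of all tuples so obtained.

\begin{prop}\label{p:dense}
For every $k\ge1$, the set $\Sigma_k$ is Zariski dense in $\rM_k^{\gamma+1}$.
\end{prop}

\begin{proof}
The bundle $W=V_0\otimes\C^k$ is good. Take a family $(V_y)_{y\in S}$ of bundles over a smooth variety, with $V_{y_0}=W$ and with surjective Kodaira--Spencer map at $y_0$. After shrinking $S$, every $V_y$ is good, $\xi_0(V_y)$ is invertible, and the spaces $\rH^0(V_y\otimes E_+)$ form a trivial vector bundle. We get a morphism
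\[
\beta_k:S\to\rM_k^\gamma,\qquad y\mapsto\bigl(\xi_0(V_y)^{-1}\xi_a(V_y)\bigr)_{1\le a\le\gamma}.
\]
As $\Sigma_k$ is stable under left multiplication by $\GL_k$, it suffices to prove that the differential of $\beta_k$ at $y_0$ is surjective.

The matrices forming $\beta_k(y_0)$ are scalar. So their first order variation does not depend on how a basis of $\rH^0(W\otimes E_+)$ is extended to a first order deformation of $W$. The differential is thus the composition of the Kodaira--Spencer map with a canonical linear map
\[
\delta:\Ext^1(W,W)=\Ext^1(V_0,V_0)\otimes\rM_k\to\End(\rH^0(W\otimes E_+))^{\gamma}=\C^\gamma\otimes\rM_k.
\]
Being canonical, $\delta$ commutes with the action of $\mathrm{Aut}(W)=\GL_k$ by conjugation. Direct sums of deformations of $V_0$ show that $\delta(\eta\otimes Q)=d\beta(\eta)\otimes Q$ for a diagonal matrix $Q$. The conjugates of the diagonal matrices span $\rM_k$. Hence $\delta=d\beta\otimes\id$, which is bijective by lemma \ref{l:level1}.
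\end{proof}

\subsection{Restriction of theta functions to pencils}

\begin{secnumber}\label{sss:EP}
Let $N\ge1$ with $cN\le h$, and $\bP=\rM_N^{\gamma+1}$. For $P\in\bP$, let
\[
0\to\C^N\otimes E_-\to F_P\to\C^N\otimes E_+\to0
\]
be the extension of class $\sum_aP_a\otimes\xi_a$, and set $E_P=F_P\oplus E_0^{\oplus(h-cN)}$. The bundles $E_P$ form a family over $\bP$, of rank $r$, degree $d$ and constant determinant. Twisting $E_\pm$ and $E_0$ by a suitable line bundle of degree zero, and the test bundles by its inverse, we may assume that this determinant is $\Lambda$. The isomorphism class of $E_P$ depends only on the $\GL_N\times\GL_N$-orbit of $P$.

For a good test bundle $V$, the long exact sequence shows that the relative cohomology of the family $(V\otimes E_P)_P$ is computed by the complex
\begin{equation}\label{eq:complex}
\sum_aP_a\otimes\xi_a(V):\ \C^N\otimes\rH^0(V\otimes E_+)\to\C^N\otimes\rH^1(V\otimes E_-).
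\end{equation}
Its determinant is $D_A(P)$, where $A\in\Sigma_k$ is a tuple associated to $V$.

Let $\bP^{\mathrm{ss}}$ be the open set of pencils at which some $R_k$, $k\ge1$, does not vanish. Its complement is contained in $\{\det P_0=\det P_1=0\}$, so it has codimension $\ge2$.
\end{secnumber}

\begin{theorem}\label{t:surj}
\textnormal{(i)} For $P\in\bP^{\mathrm{ss}}$, the bundle $E_P$ is semi-stable.

\textnormal{(ii)} Let $\varphi:\bP^{\mathrm{ss}}\to\SU_X(r,\Lambda)$ be the classifying map. The line bundle $\varphi^*\LL$ is trivial, and the pullback of sections defines a surjective homomorphism of graded algebras
\[
\varphi^*:\cA\twoheadrightarrow R(N,\gamma),\qquad\varphi^*(\cA_k)=R_k.
\]
In particular, $\Proj R(N,\gamma)$ is a closed subvariety of $\SU_X(r,\Lambda)$.
\end{theorem}

\begin{proof}
(i) By theorem \ref{t:FFT} and proposition \ref{p:dense}, $R_k$ is spanned by the $D_A$ with $A\in\Sigma_k$. So for $P\in\bP^{\mathrm{ss}}$, the map \eqref{eq:complex} is bijective for some good $V$. Then $\rH^0(V\otimes E_P)=0$, and $E_P$ is semi-stable by \ref{sss:theta}.

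(ii) The variety $\bP^{\mathrm{ss}}$ is the complement of a closed subset of codimension $\ge2$ in an affine space. So its line bundles are trivial, its regular functions are polynomials and its units are constant. We fix a trivialization of $\varphi^*\LL$ and obtain a homomorphism $\varphi^*:\cA\to\C[\bP]$. By \ref{sss:theta} and \eqref{eq:complex}, for a good $V$ with associated tuple $A$, the polynomial $\varphi^*\theta_V$ is a non-zero constant multiple of $D_A$. Hence $R_k\subset\varphi^*(\cA_k)$.

In particular, there exists $\vartheta\in\cA_1$ with $\varphi^*\vartheta=\det P_0$. For $f\in\cA_k$, the rational function $\varphi^*f/(\det P_0)^k$ is the pullback of $f/\vartheta^k$. It is invariant under $\GL_N\times\GL_N$, since $\varphi$ is constant on the orbits. Therefore $\varphi^*f\in R_k$.
\end{proof}

\section{Polynomial identities and powers of the determinant bundle}\label{s:identities}

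In this section, we fix an integer $k\ge1$. We construct a tangent vector and a point of $\Proj R(N,\gamma)$ which are invisible to $R_1,\dots,R_k$, and we transfer them to the moduli space by theorem \ref{t:surj}. The first two subsections use only the inequality $\gamma\ge2$.

\subsection{A tangent vector from the standard identity}

\begin{secnumber}\label{sss:pencil}
We set
\[
n=k+1,\qquad m=2k+1,\qquad p=\min\{\gamma,m\},\qquad s=m-p.
\]
Then $p\ge2$ and $n+s=\max\{k+1,3k+2-\gamma\}$. We assume that $N\ge n+s$.

Let $T$ be the affine space of tuples $(Y_1,\dots,Y_p,u,v)$, where $Y_a\in\rM_n$, $u$ is an $n\times s$ matrix with columns $u_1,\dots,u_s$, and $v$ is an $s\times n$ matrix with rows $v_1,\dots,v_s$. We define $\iota:T\to\bP$ by sending such a tuple to the pencil
\begin{equation}\label{eq:pencil}
\begin{pmatrix}
z_01_n+\sum_{a=1}^pz_aY_a&z_0u&0\\[2pt]
-z_2v&\diag(z_0-bz_1)_{1\le b\le s}&0\\[2pt]
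0&0&z_01_{N-n-s}
\end{pmatrix}.
\end{equation}
The block diagonal subgroup $H=\GL_n\times(\C^\times)^s$ of $\GL_N$ acts on $T$ by conjugation of this pencil. The elements of $R(N,\gamma)$ are invariant under conjugation. So $\iota$ induces a homomorphism
\[
\iota^*:R(N,\gamma)\to\C[T]^H.
\]

We put $Y_{p+b}=u_bv_b\in\rM_n$ for $1\le b\le s$. The algebra $\C[T]^H$ is graded by $\mathbb{Z}_{\ge0}^m$, by the degrees in $Y_1,\dots,Y_p,u_1,\dots,u_s$; for an invariant, the degree in $v_b$ equals the degree in $u_b$. A bilinear function of $(u_b,v_b)$ is the same thing as a linear function of $Y_{p+b}$. Hence, for $I\subset\{1,\dots,m\}$, the component whose multidegree is the indicator function of $I$ is the space of $\GL_n$-invariant multilinear forms in matrices $(Y_a)_{a\in I}$.
\end{secnumber}

\begin{secnumber}\label{sss:partial}
For $f\in\C[T]^H$, let $f^{\mathrm{ml}}$ be its component of multidegree $(1,\dots,1)$, and
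\[
\Alt(f)=\sum_{\pi\in\mathfrak{S}_m}\sgn(\pi)\,f^{\mathrm{ml}}(Y_{\pi(1)},\dots,Y_{\pi(m)})\in\bigl(\textstyle\bigwedge^m\rM_n^\vee\bigr)^{\GL_n}.
\]
Since $m=2n-1$, by \ref{sss:AL}(b) there is a unique number $\partial(f)$ such that $\Alt(f)-\partial(f)\tr\St_m$ is a sum of exterior products of two invariant forms of positive degree. For $\pi\in\mathfrak{S}_m$, we have
\begin{equation}\label{eq:sign}
\partial\bigl(\tr(Y_{\pi(1)}\cdots Y_{\pi(m)})\bigr)=\sgn(\pi).
\end{equation}

Let $\mathfrak{n}$ be the augmentation ideal of $\C[T]^H$. If $f\in\mathfrak{n}^2$, then $f^{\mathrm{ml}}$ is a sum of products of two invariant multilinear forms in complementary non-empty sets of variables. The alternation of such a product is a multiple of the exterior product of the alternations of its factors. So $\partial$ vanishes on $\C+\mathfrak{n}^2$, and we obtain a homomorphism of algebras
\begin{equation}\label{eq:psi}
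\psi:R(N,\gamma)\to\C[\varepsilon],\qquad f\mapsto(\iota^*f)(0)+\varepsilon\,\partial(\iota^*f).
\end{equation}
The coefficient of $z_0$ in \eqref{eq:pencil} is unipotent, so $\psi(\det P_0)=1$.
\end{secnumber}

\begin{lemma}\label{l:derivative}
Let $j\ge1$ and $A=(1,A_1,\dots,A_\gamma)\in\rM_j^{\gamma+1}$ be such that $\Delta=\prod_{b=1}^s\det(1-bA_1)$ is non-zero. We set
\[
C_a=A_a\quad(1\le a\le p),\qquad C_{p+b}=(1-bA_1)^{-1}A_2\quad(1\le b\le s).
\]
Then $\partial(\iota^*D_A)=\frac{\Delta}{m}\,\tr\St_m(C_1,\dots,C_m)$.
\end{lemma}

\begin{proof}
Taking the Schur complement of the middle block of \eqref{eq:pencil}, we find
\[
\iota^*D_A=\Delta\cdot\det(1+M),\qquad M=\sum_{a=1}^mY_a\otimes C_a.
\]
We have an identity of formal series
\[
\det(1+M)=\exp\Bigl(\sum_{l\ge1}\frac{(-1)^{l-1}}{l}\tr M^l\Bigr),
\]
and each $\tr M^l$ belongs to $\mathfrak{n}$. As $m$ is odd, the component of multidegree $(1,\dots,1)$ of $\det(1+M)$ is congruent modulo $\mathfrak{n}^2$ to
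\[
\frac1m\sum_{\pi\in\mathfrak{S}_m}\tr(Y_{\pi(1)}\cdots Y_{\pi(m)})\,\tr(C_{\pi(1)}\cdots C_{\pi(m)}).
\]
We conclude by \eqref{eq:sign}.
\end{proof}

\begin{lemma}\label{l:nonzero}
There exist $j\ge1$ and $A$ as in lemma \ref{l:derivative} with $\tr\St_m(C_1,\dots,C_m)\neq0$.
\end{lemma}

\begin{proof}
We replace $A_a$ by $\lambda A_a$ for $a\ge1$, with $\lambda$ small. Then
\[
C_{p+b}=\sum_{i\ge0}b^i\lambda^{i+1}A_1^iA_2.
\]
The polynomial $\St_m$ is multilinear and alternating, and $\lambda A_2$ is already one of its arguments. So in its expansion, only the terms with $s$ distinct exponents $i\ge1$ survive. The coefficient of the lowest possible power of $\lambda$ is $\det(b^i)_{1\le b,i\le s}\cdot f(A_1,\dots,A_p)$, where
\[
f=\St_m(x_1,\dots,x_p,\ x_1x_2,\ x_1^2x_2,\ \dots,\ x_1^sx_2).
\]
The Vandermonde determinant is non-zero. It remains to find matrices on which $\tr f\neq0$.

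We call the $m$ arguments of $\St_m$ in this formula the \textit{blocks}. Choose an ordering of the blocks in which $x_1$ is immediately followed by $x_1^sx_2$, and let $\mathbf{w}=x_{a_1}\cdots x_{a_j}$ be the resulting word. We claim that the only orderings which give a cyclic rotation of $\mathbf{w}$ are the $m$ cyclic rotations of the chosen one. Indeed, every block other than $x_1$ contains exactly one letter different from $x_1$, and ends with it. So the cyclic subword $x_1^{s+1}x_2$ can only come from the block $x_1$ followed by the block $x_1^sx_2$. The cyclic order of the remaining blocks is recovered by cutting after each letter different from $x_1$. This proves the claim. Since $m$ is odd, these $m$ orderings have the same sign.

Let $(e_{i,i'})$ be the matrix units of $\rM_j$, with indices modulo $j$, and set $A_a=\sum_{i:\,a_i=a}e_{i,i+1}$. The trace of a word of length $j$ in these matrices is positive if the word is a cyclic rotation of $\mathbf{w}$, and zero otherwise. Hence $\tr f(A)=\pm m\tr\mathbf{w}(A)\neq0$.
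\end{proof}

\begin{prop}\label{p:tangent}
Assume $N\ge\max\{k+1,3k+2-\gamma\}$. The homomorphism $\psi$ of \eqref{eq:psi} sends $R_j$ into $\C$ for every $j\le k$, but its image is not contained in $\C$.
\end{prop}

\begin{proof}
By theorem \ref{t:FFT}, the space $R_j$ is spanned by the functions $D_A$ of lemma \ref{l:derivative}. For $j\le k$, we have $\partial(\iota^*D_A)=0$ by that lemma and \ref{sss:AL}(a). The second assertion follows from lemmas \ref{l:derivative} and \ref{l:nonzero}.
\end{proof}

\subsection{A base point from the Cayley--Hamilton theorem}

\begin{prop}[cf.\ \cite{DM17}]\label{p:base}
Assume $N\ge2k(k+1)$. There exists a pencil $P\in\bP^{\mathrm{ss}}$ at which $R_1,\dots,R_k$ vanish.
\end{prop}

\begin{proof}
By adding diagonal entries equal to $z_0$, we reduce to $N=2k(k+1)$. We consider the unknowns $x_{i,l}$ for $0\le i,l\le k$, and $y_{i,l}$ for $1\le i\le k-1$, $0\le l\le k$. We put $y_{0,l}=0$ and $y_{k,l}=x_{k,l}$. Let $P$ be the matrix of the linear system
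\begin{align*}
z_0\,x_{i,l+1}&=z_2\,x_{i,l}&&(0\le i\le k,\ 0\le l<k),\\
z_0\,(y_{i,l}-x_{i,l})&=z_1\,y_{i+1,l}&&(0\le i<k,\ 0\le l\le k),
\end{align*}
which has $N$ unknowns and $N$ equations.

Let $A=(1,A_1,\dots,A_\gamma)\in\rM_j^{\gamma+1}$. We substitute $A_a$ for $z_a$, take the unknowns in $\C^j$, and write $x_i=x_{i,0}$. Eliminating the other unknowns, we see that $D_A(P)=0$ if and only if the system
\begin{equation}\label{eq:CH}
\sum_{i=0}^kA_1^iA_2^l\,x_i=0\qquad(0\le l\le k)
\end{equation}
has a non-zero solution.

If $j\le k$, the characteristic polynomial of $A_1$ gives a non-trivial relation $\sum_{i=0}^kc_iA_1^i=0$. Then $x_i=c_ix$ solves \eqref{eq:CH} for every $x\in\C^j$. By theorem \ref{t:FFT}, $R_j$ vanishes at $P$.

Now let $j=k+1$ and let $\zeta$ be a primitive $(k+1)$-th root of unity. Choose invertible matrices with $A_1A_2=\zeta A_2A_1$. The system \eqref{eq:CH} becomes $\sum_i\zeta^{il}A_1^ix_i=0$ for $0\le l\le k$. As the matrix $(\zeta^{il})$ is invertible, it has only the zero solution. So $D_A(P)\neq0$ and $P\in\bP^{\mathrm{ss}}$.
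\end{proof}

\subsection{Application to the moduli spaces}

The following theorem specializes to theorem \ref{t:B} when $\Lambda=\OO_X$, in which case $(h,c,\gamma)=(r,2,g)$.

\begin{theorem}\label{t:general}
We keep the notation of section \ref{s:pencils}.

\textnormal{(i)} Assume $h\ge c\cdot\max\{k+1,3k+2-\gamma\}$. There exists a non-zero tangent vector of $\SU_X(r,\Lambda)$, at a point outside the base locus of $\LL$, which is killed by the differentials of the maps defined by $\LL,\LL^2,\dots,\LL^k$. In particular, $\LL^k$ is not very ample. Moreover, $\cA$ is not generated in degrees $\le k$.

\textnormal{(ii)} Assume $h\ge2ck(k+1)$. Then $\LL,\LL^2,\dots,\LL^k$ have a common base point on $\SU_X(r,\Lambda)$.
\end{theorem}

\begin{proof}
(i) We take $N=\max\{k+1,3k+2-\gamma\}$ and consider $\Psi=\psi\circ\varphi^*:\cA\to\C[\varepsilon]$. By theorem \ref{t:surj} and proposition \ref{p:tangent}, we have $\Psi(\cA_j)\subset\C$ for $j\le k$, and $\Psi(\cA)\not\subset\C$. So $\cA_1,\dots,\cA_k$ do not generate $\cA$.

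Let $\vartheta\in\cA_1$ be a section with $\varphi^*\vartheta=\det P_0$, so that $\Psi(\vartheta)=1$. Since $\LL$ is ample, the open set $\{\vartheta\neq0\}$ is $\Spec\cA/(\vartheta-1)$. Thus $\Psi$ defines a non-constant morphism from $\Spec\C[\varepsilon]$ to this open set, that is, a non-zero tangent vector. For $j\le k$ and $f\in\cA_j$, the function $f/\vartheta^j$ pulls back to the constant $\Psi(f)$. These functions are the affine coordinates of the map defined by $\LL^j$, whose differential therefore kills the tangent vector.

(ii) We take $N=2k(k+1)$ and the pencil $P$ of proposition \ref{p:base}. By theorem \ref{t:surj}, the bundle $E_P$ is semi-stable, and $\varphi^*(\cA_j)=R_j$ vanishes at $P$ for $1\le j\le k$. Hence all the sections of $\LL^j$ vanish at the class of $E_P$.
\end{proof}

\end{document}
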